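\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Hh}{\mathrm{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\title{Diagonal sublattices and the rank conjecture\\ for products of equidimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $(\Z/2)^r$ acts freely on $(S^n)^k$, then $r\leq k$, whatever the induced action on homology. This settles the cases $n=3$ and $n=7$, which were left open by the work of Adem and Browder and of Yal\c{c}\i n. It completes the proof of the rank conjecture for products of spheres of equal dimension, at every prime. In the two remaining dimensions the homology need not be a permutation module, and we replace that property by a theorem about arbitrary lattices. The method also applies to actions that are not free, and to homologically trivial actions on $(S^n)^k\times(S^{n+1})^l$.

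\medskip
\noindent\textbf{keywords}: elementary abelian $p$-groups, lattices, permutation modules, free actions, products of spheres
\end{abstract}

\section{Introduction}

Fix a prime $p$, and write $R=\Z_{(p)}$ and $\F=R/pR$. The letter $E$ always stands for an elementary abelian $p$-group of rank $r$. An $RE$-\emph{lattice} is an $RE$-module that is free of finite rank over $R$, and an $E$-\emph{complex} is a finite-dimensional $E$-CW complex.

The \emph{rank conjecture} asserts that $r\leq k$ whenever $E$ acts freely on $S^{n_1}\times\dots\times S^{n_k}$. The case $k=1$ is due to Smith \cite{Smith}, and the case $k=2$ to Conner \cite{Conner} and Heller \cite{Heller}. For spheres of equal dimension the following is known.

\begin{theorem}\label{known}
Suppose that $E$ acts freely on $(S^n)^k$. Then $r\leq k$ in each of these cases:
\begin{enumerate}
\item $E$ acts trivially on integral homology (Carlsson \cite{Car80,Car82}),
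\item $p$ is odd, or $p=2$ and $n\neq 1,3,7$ (Adem and Browder \cite{AB}),
\item $p=2$ and $n=1$ (Yal\c{c}\i n \cite{Yal}).
\end{enumerate}
\end{theorem}

For unequal dimensions, the conjecture holds when $p$ is large compared with the dimension of the product \cite{Hanke}. It also holds when the $n_i$ are large in terms of $k$, $E$ and their differences \cite{OY}. Neither result covers $p=2$ and $n=3,7$, and as far as we know these cases have remained open since \cite{AB}.

The difficulty lies in the module $\Hh_n((S^n)^k;\F_2)$. For $n\neq1,3,7$ it is always a permutation module, by the Hopf invariant one theorem, and the argument of \cite{AB} at $p=2$ depends on this (see also \cite{ABen}). For $n=1,3,7$ the sphere has a multiplication, and other modules can occur (Example \ref{nonperm}). Our main result needs no information about this module.

\begin{theorem}\label{main}
Let $p=2$, let $n$ be odd, and let $X$ be an $E$-complex whose cohomology ring with coefficients in $R$ is isomorphic to that of $(S^n)^k$. Then some point of $X$ has a stabilizer of rank at least $r-k$. In particular, if the action is free, then $r\leq k$.
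\end{theorem}

\begin{cor}\label{cor}
\begin{enumerate}
\item For all $n,k\geq1$ and every prime $p$, a finite group that acts freely on $(S^n)^k$ has $p$-rank at most $k$.
\item Let $p=2$ and let $n$ be odd. If an $E$-complex is homotopy equivalent to $(S^1)^j\times(S^n)^k$, then it has a stabilizer of rank at least $r-j-k$.
\end{enumerate}
\end{cor}

Theorem \ref{main} is deduced from a statement about lattices, for which we need a definition.

\begin{defn}
A lattice is \emph{diagonal} if it is a direct sum of lattices of rank one.
\end{defn}

\begin{theorem}\label{lattice}
Let $p=2$ and let $M$ be an $RE$-lattice of rank $k$. There are a subgroup $H\leq E$ and an $RH$-lattice $N$ with $2M\subseteq N\subseteq M$ such that:
\begin{enumerate}
\item $N$ is a diagonal $RH$-lattice,
\item the restriction map $\Ext^m_{RE}(M,R)\to\Ext^m_{RH}(N,R)$ is zero for every $m\geq1$,
\item $[E:H]\,[M:N]=2^k$.
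\end{enumerate}
\end{theorem}

A variant of the same induction treats a family of products of unequal dimensions, for every prime and with no lower bound on the dimensions.

\begin{theorem}\label{consecutive}
Let $p$ be any prime and $n\geq1$. Let $X$ be an $E$-complex whose cohomology ring with coefficients in $R$ is isomorphic to that of $(S^n)^k\times(S^{n+1})^l$, and suppose that $E$ acts trivially on this ring. Then some point of $X$ has a stabilizer of rank at least $r-k-l$.
\end{theorem}

We do not prove the rank conjecture for arbitrary dimensions $n_i$.

The proof of Theorem \ref{lattice} has features in common with Estanislau's extension \cite{Est} of Weiss' recognition theorem for permutation modules \cite{Weiss}. There, a lattice is studied along a descending chain of subgroups. The relevant submodules are located modulo $p$ by comparing invariants with coinvariants, and decompositions are then lifted by means of idempotents. We work with a lattice that is not a permutation module, and we measure how much must be given up to make it diagonal. Each time the subgroup is halved, the comparison of invariants with coinvariants shows that every extension class vanishes on one more vector of $M/2M$. This allows the sublattice to be doubled, so the product in part 3 does not change.

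Several ingredients have earlier sources. Bounding $r$ by the divisibility of the top cohomology class is Browder's method \cite{Br83,Br88}, and the complexes used in Proposition \ref{degree} are those of Benson and Carlson \cite{BC}. Restriction to the subgroup acting trivially on homology is used for odd $p$ in \cite{AB}, and restriction to subgroups of index two is the natural tool for $n=1$ \cite{Yal}. What is new here is the simultaneous choice of $H$ and $N$. In general one cannot take $H=E$ (Example \ref{needH}) or $N=M$ (Example \ref{needN}).

\section{Preliminaries}

For a lattice $M$ we write $\overline M=M/pM$, and $M^*$ for its dual. We identify $\Ext^m_{RE}(M,R)$ with $\Hh^m(E,M^*)$, so that each class $\alpha$ has a reduction $\overline\alpha\in\Ext^m_{\F E}(\overline M,\F)$. Reduction commutes with restriction to subgroups and with pulling back along maps of lattices.

The lattice of rank one with character $\chi\colon E\to\{\pm1\}$ is denoted by $R_\chi$. It is self-dual, and $\chi$ is trivial when $p$ is odd. In this section $H$ is any elementary abelian $p$-group.

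\begin{lemma}\label{exponent}
Let $N$ be a diagonal $RH$-lattice and $m\geq1$. Then $p$ annihilates $\Ext^m_{RH}(N,R)$, and the reduction map $\Ext^m_{RH}(N,R)\to\Ext^m_{\F H}(\overline N,\F)$ is injective.
\end{lemma}

\begin{proof}
We may assume that $N=R_\chi$. If $\chi$ is trivial, then $p\,\Hh^m(H,R)=0$ by the K\"unneth formula. Otherwise $p=2$ and some $h\in H$ acts on $R_\chi$ as $-1$. A central element induces the identity on cohomology, so $2\,\Hh^m(H,R_\chi)=0$. In both cases the kernel of reduction is $p\,\Hh^m(H,R_\chi)=0$.
\end{proof}

The next lemma is classical. It recognizes diagonal lattices from their reductions.

\begin{lemma}\label{diag}
Let $p=2$ and let $N$ be an $RH$-lattice. If $H$ acts trivially on $\overline N$, then $N$ is diagonal.
\end{lemma}

\begin{proof}
The commuting idempotents $(1\pm h)/2$, for $h\in H$, preserve $N$. Thus $N$ is the direct sum of the simultaneous eigenlattices of $H$, and any basis of an eigenlattice splits it into lattices of rank one.
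\end{proof}

\begin{lemma}\label{coinv}
Let $K\leq H$, and let $P$ be a finite-dimensional $\F H$-module on which $K$ acts trivially. If $\beta\in\Ext^m_{\F H}(P,\F)$, then the restriction of $\beta$ to $K$, regarded as an element of
\[
\Ext^m_{\F K}(P,\F)=\Hom_\F\bigl(P,\Hh^m(K,\F)\bigr),
\]
factors through the coinvariants $P_H$.
\end{lemma}

\begin{proof}
A class restricted from $H$ is fixed by the conjugation action of $H$ on $\Hh^m(K,P^*)=P^*\otimes\Hh^m(K,\F)$. As $H$ is abelian, it acts trivially on the second factor. So the corresponding linear map $b$ satisfies $b(gx)=b(x)$ for all $g\in H$ and $x\in P$.
\end{proof}

Now let $X$ be an $E$-complex and let $C$ be its cellular cochain complex with coefficients in $R$. This is a bounded complex of $RE$-modules. For $H\leq E$, the Borel cohomology of $X$ with twisted coefficients is
\[
\Hh^i_H(X;R_\chi)=\Hh^i(H,C\otimes R_\chi)=\Hom_{D(RH)}(R_\chi[-i],C),
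\]
where $D(RH)$ is the derived category. There are cup products
\[
\Hh^i_H(X;R_\chi)\times\Hh^j_H(X;R_\psi)\to\Hh^{i+j}_H(X;R_{\chi\psi}),
\]
and the forgetful maps to $\Hh^*(X;R)$ are multiplicative. We say that $x\in\Hh^i(X;R)$ \emph{lifts over $H$} if it comes from $\Hh^i_H(X;R_\chi)$ for some $\chi$. A product of classes that lift over $H$ therefore lifts over $H$.

Suppose that the reduced cohomology of $X$ vanishes in degrees less than $n$, and that $M=\Hh^n(X;R)$ is a lattice. The truncation of $C$ lies in a triangle
\begin{equation}\label{triangle}
R\longrightarrow\tau_{\leq n}C\longrightarrow M[-n]\stackrel{\alpha}{\longrightarrow}R[1],
\end{equation}
which defines a class $\alpha\in\Ext^{n+1}_{RE}(M,R)$.

\begin{lemma}\label{lift}
Let $H\leq E$ and let $N\subseteq M$ be an $RH$-sublattice such that $\alpha$ restricts to zero in $\Ext^{n+1}_{RH}(N,R)$. Then the inclusion of $N$ is induced by a morphism $\sigma\colon N[-n]\to\tau_{\leq n}C$ in $D(RH)$. In particular, every common eigenvector of $H$ in $N$ lifts over $H$.
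\end{lemma}

\begin{proof}
Apply $\Hom_{D(RH)}(N[-n],-)$ to \eqref{triangle} to obtain $\sigma$. An eigenvector is a map $R_\chi\to N$, and we compose it with $\sigma$ and with $\tau_{\leq n}C\to C$.
\end{proof}

The following is a form of Browder's degree argument \cite{Br83,Br88}. We prove it in the generality that we need.

\begin{prop}\label{degree}
Let $H$ have rank $h$, and let $X$ be an $H$-complex all of whose stabilizers have rank at most $s$. Suppose that $\Hh^d(X;R)$ is free of rank one over $R$ and that $\Hh^i(X;R)=0$ for $i>d$. If $p^a$ times a generator of $\Hh^d(X;R)$ lifts over $H$, then $h\leq a+s$.
\end{prop}

\begin{proof}
We may assume that $s<h$. Let $\omega\in\Hh^d_H(X;R_\delta)$ be the lift. Then $\delta$ is the character of $H$ on $\Hh^d(X;R)$.

For $1\leq j\leq s$, let $\zeta_j\in\Hh^{e_j}(H,R)$ be the Chern class $c_{p^h-p^{h-j}}$ of the regular complex representation of $H$, so that $e_j\geq2$. If $A\leq H$ has rank $t\leq s$, then the regular representation restricts to $p^{h-t}$ copies of that of $A$. Hence, up to sign and modulo $p$, the classes $\zeta_1,\dots,\zeta_t$ restrict to the $p^{h-t}$-th powers of the Dickson invariants of the subalgebra of $\Hh^*(A,\F)$ generated by first Chern classes \cite{Wil}. It follows that $\Hh^*(A,\F)$ is a finitely generated module over $\F[\zeta_1,\dots,\zeta_s]$.

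Choose bounded complexes of $RH$-lattices $K_j$ that fit into triangles
\[
R[-e_j]\stackrel{\zeta_j}{\longrightarrow}R\longrightarrow K_j\longrightarrow R[1-e_j].
\]
The cohomology of $K_j$ is $R$ in degrees $0$ and $e_j-1$, and zero elsewhere. Since $p\zeta_j=0$, there is a morphism $R[1-e_j]\to K_j$ inducing multiplication by $p$ on the top cohomology. Put
\[
K=R_\delta\otimes K_1\otimes\dots\otimes K_s,\qquad T=C\otimes K,\qquad D=d+\sum_j(e_j-1).
\]
(For a free action we take $s=0$, and then $K=R_\delta$.) The top cohomology of $T$ is the trivial lattice $R$, in degree $D$, so there is a canonical morphism $T\to R[-D]$. Tensoring $\omega$ with the morphisms above gives a class in $\Hh^D(H,T)$ whose image in $\Hh^0(H,R)=R$ is $p^{a+s}$ times a unit. Consider the commutative square
\[
\begin{array}{ccl}
\Hh^D(H,T)&\longrightarrow&\Hh^0(H,R)=R\\
\downarrow&&\quad\downarrow\\
\widehat\Hh^D(H,T)&\longrightarrow&\widehat\Hh^0(H,R)=R/p^hR,
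\end{array}
\]
whose bottom row is Tate hypercohomology. If $\widehat\Hh^*(H,T)=0$, then $p^h$ divides $p^{a+s}$, as required.

It remains to prove this vanishing. The complex $C$ is bounded, and each of its terms is a product of modules coinduced from stabilizers. By Shapiro's Lemma, it is enough to show that $\widehat\Hh^*(A,K)=0$ for every $A\leq H$ of rank at most $s$.

The module $\Hh^*(A,K/pK)$ is finitely generated over $\F[\zeta_1,\dots,\zeta_s]$. The long exact sequence of the triangle defining $K_j$ shows that $\zeta_j^2$ annihilates it. So it vanishes in large degrees. As $A$ is a $p$-group, $K/pK$ is then a perfect complex of $\F A$-modules, and $\widehat\Hh^*(A,K/pK)=0$. Multiplication by $p$ is therefore bijective on $\widehat\Hh^*(A,K)$. This group is annihilated by $|A|$, so it is zero.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{lattice}]
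The $\Q E$-module $\Q\otimes M$ is a sum of one-dimensional modules. Intersecting $M$ with a complete invariant flag gives $RE$-sublattices
\[
0=M_0\subset M_1\subset\dots\subset M_k=M
\]
whose successive quotients are lattices of rank one. Each $M_j$ is an $R$-direct summand of $M$, so we may regard $\overline{M_j}$ as a submodule of $\overline M$.

We construct subgroups $E=H_0\geq H_1\geq\dots\geq H_k$ and $R$-submodules $N_j$ with $2M_j\subseteq N_j\subseteq M_j$. Writing $U_j=N_j/2M_j\subseteq\overline M$, they will satisfy:
\begin{enumerate}
\item[(a)] $(h-1)N_j\subseteq2N_j$ for all $h\in H_j$,
\item[(b)] $[E:H_j]=|U_j|$,
\item[(c)] the restriction map $\Ext^m_{\F E}(\overline M,\F)\to\Ext^m_{\F H_j}(U_j,\F)$ is zero for all $m\geq1$.
\end{enumerate}
By (a), $N_j$ is an $RH_j$-lattice, so (c) makes sense. Applying (a) to $2M_j\subseteq N_j$ and dividing by $2$, we also get
\begin{equation}\label{trivialquot}
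(h-1)M_j\subseteq N_j\qquad\text{for all }h\in H_j.
\end{equation}

We start with $N_0=0$. Suppose that $H_j$ and $N_j$ have been constructed for some $j<k$. Choose $v$ with $M_{j+1}=M_j\oplus Rv$, and let $\chi$ be the character of $M_{j+1}/M_j$. For $g\in E$ put
\[
c(g)=(g-\chi(g))v\in M_j.
\]
Then $c(gh)=g\,c(h)+\chi(h)c(g)$. By \eqref{trivialquot} and the inclusion $2M_j\subseteq N_j$, the map $c$ induces a group homomorphism
\[
\bar c\colon H_j\longrightarrow M_j/N_j=\overline{M_j}/U_j.
\]
We define
\[
H_{j+1}=\ker\bar c,\qquad N_{j+1}=N_j+2Rv+\sum_{g\in H_j}R\,c(g).
\]
Clearly $2M_{j+1}\subseteq N_{j+1}\subseteq M_{j+1}$. We check the three conditions in turn.

\smallskip
(a) Let $h\in H_{j+1}$, so that $c(h)\in N_j$. Since $\chi(h)=\pm1$, it suffices to show that $h-\chi(h)$ sends each generator of $N_{j+1}$ into $2N_{j+1}$. For elements of $N_j$ this is the induction hypothesis. Next,
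\[
(h-\chi(h))\,2v=2c(h)\in2N_j.
\]
Finally, let $g\in H_j$. As $E$ is abelian,
\[
(h-\chi(h))\,c(g)=(g-\chi(g))\,c(h)\in(g-\chi(g))N_j\subseteq2N_j,
\]
where the last inclusion is condition (a) for $H_j$ and $N_j$.

\smallskip
(b) The image of $\bar c$ is a subgroup of an $\F_2$-vector space, hence a subspace. By the definition of $N_{j+1}$, this subspace is $U_{j+1}/U_j$. Thus $[H_j:H_{j+1}]=|U_{j+1}/U_j|$.

\smallskip
(c) Let $\gamma\in\Ext^m_{\F E}(\overline M,\F)$. By the induction hypothesis, the restriction of $\gamma$ to $H_j$ vanishes on $U_j$. It is therefore the pullback of a class
\[
\beta\in\Ext^m_{\F H_j}(\overline M/U_j,\F).
\]
Consider the $\F H_j$-submodule $P=\overline{M_{j+1}}/U_j$ of $\overline M/U_j$, and let $\bar v\in P$ be the image of $v$. We have $(g-1)\bar v=\bar c(g)$ for $g\in H_j$. So $H_{j+1}$ fixes $\bar v$, and by \eqref{trivialquot} it acts trivially on all of $P$.

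By Lemma \ref{coinv}, the restriction of $\beta$ to $H_{j+1}$ and $P$ is a linear map $P\to\Hh^m(H_{j+1},\F)$ that vanishes on $(g-1)\bar v$ for every $g\in H_j$. These vectors make up $U_{j+1}/U_j$. Hence $\beta$ restricts to zero in $\Ext^m_{\F H_{j+1}}(U_{j+1}/U_j,\F)$. The restriction of $\gamma$ to $H_{j+1}$ and $U_{j+1}$ is the pullback of this class, so it is zero too.

\smallskip
This completes the construction. Put $H=H_k$, $N=N_k$ and $U=U_k$. Part 1 of the theorem follows from (a) and Lemma \ref{diag}. Part 3 follows from (b), because $[M:N]=2^k/|U|$.

For part 2, let $\alpha\in\Ext^m_{RE}(M,R)$, and let $\alpha'$ be its restriction to $H$ and $N$. The map $\overline N\to\overline M$ induced by the inclusion factors through $U$. So $\overline{\alpha'}=0$ by (c), and then $\alpha'=0$ by Lemma \ref{exponent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M=\Hh^n(X;R)$. Since $n$ is odd, $\Hh^*(X;R)$ is the exterior algebra on $M$. Take $H$ and $N$ as in Theorem \ref{lattice}, and write $[E:H]=2^u$, so that $[M:N]=2^{k-u}$.

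The class $\alpha$ of \eqref{triangle} restricts to zero in $\Ext^{n+1}_{RH}(N,R)$. As $N$ is diagonal, it has a basis $x_1,\dots,x_k$ of common eigenvectors of $H$. Each $x_i$ lifts over $H$ by Lemma \ref{lift}, and hence so does the product $x_1\cdots x_k$. This product is $2^{k-u}$ times a generator of $\Hh^{kn}(X;R)=\bigwedge^kM$.

Let $s$ be the largest rank of a stabilizer in $E$. The group $H$ has rank $r-u$, and its stabilizers have rank at most $s$. Proposition \ref{degree} gives
\[
r-u\leq(k-u)+s,
\]
that is, $s\geq r-k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\begin{enumerate}
\item Restrict the action to an elementary abelian $p$-subgroup $E$. If $p$ is odd or $n$ is even, apply Theorem \ref{known}. Otherwise, note that the orbit space is a closed manifold, and so is homotopy equivalent to a finite-dimensional CW complex. The corresponding cover is a free $E$-complex homotopy equivalent to $(S^n)^k$, and Theorem \ref{main} applies.

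\item For $n=1$ this is Theorem \ref{main}, so let $n\geq3$. The universal cover $\widetilde X$ of the given complex $X$ is homotopy equivalent to $(S^n)^k$. It carries an action of an extension $\Gamma$ of $E$ by $\pi_1(X)=\Z^j$, lifting the action of $E$.

Since $\Hh^2(E,\mathbb{R}^j)=0$, the group $\Gamma$ acts affinely on $\mathbb{R}^j$, with $\Z^j$ acting by the standard translations. Thus $E$ acts smoothly on the torus $\mathbb{R}^j/\Z^j$. By Theorem \ref{main}, some point of the torus has a stabilizer $A$ of rank at least $r-j$.

The stabilizer in $\Gamma$ of a preimage of this point maps isomorphically onto $A$. Applying Theorem \ref{main} to its action on $\widetilde X$, we find a point fixed by a subgroup of rank at least $r-j-k$. Its image in $X$ is the point required.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{consecutive}]
Let $x_1,\dots,x_k$ and $z_1,\dots,z_l$ be the standard generators of the cohomology ring, of degrees $n$ and $n+1$ respectively. Let $M=\Hh^n(X;R)$, which is now a trivial lattice. For $H\leq E$, Lemma \ref{exponent} allows us to regard the restriction of the class $\alpha$ of \eqref{triangle} as a linear map
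\[
\alpha_H\colon\overline M\to\Hh^{n+1}(H,R).
\]
We also identify $\Hh^2(H,R)$ with $\Hom(H,\F)$, and $\Hh^2(H,M)$ with $\Hom(H,\overline M)$.

The triangle
\[
\tau_{\leq n}C\longrightarrow\tau_{\leq n+1}C\longrightarrow\Hh^{n+1}(X;R)[-n-1]\longrightarrow(\tau_{\leq n}C)[1]
\]
assigns to each $z_j$ a class $\xi_j\in\Hh^{n+2}(E,\tau_{\leq n}C)$. If $p\xi_j$ restricts to zero on $H$, then $pz_j$ lifts over $H$. Let $c_j\in\Hh^2(E,M)=\Hom(E,\overline M)$ be the image of $\xi_j$. The long exact sequence of \eqref{triangle} gives
\begin{equation}\label{relation}
\alpha\cup c_j=0\quad\text{in }\Hh^{n+3}(E,R).
\end{equation}

Put $H_0=E$ and $U_0=0$. For $1\leq j\leq l$ define
\[
H_j=\{g\in H_{j-1}:c_j(g)\in U_{j-1}\},\qquad U_j=U_{j-1}+c_j(H_{j-1})\subseteq\overline M.
\]
Then $[E:H_j]=|U_j|$. We claim that $\alpha_{H_j}(U_j)=0$, and we argue by induction on $j$.

Choose $w_1,\dots,w_t\in U_j$ giving a basis of $U_j/U_{j-1}$. On $H_{j-1}$ we can write $c_j\equiv\sum_iy_i\otimes w_i$ modulo $U_{j-1}$. Here $y_1,\dots,y_t\in\Hom(H_{j-1},\F)=\Hh^2(H_{j-1},R)$ are linearly independent, and their common kernel is $H_j$. By \eqref{relation} and the induction hypothesis,
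\[
\sum_i y_i\,\alpha_{H_{j-1}}(w_i)=0.
\]
The reductions of the $y_i$ form a regular sequence in $\Hh^*(H_{j-1},\F)$. So the reduction of each $\alpha_{H_{j-1}}(w_i)$ lies in the ideal that they generate, and this ideal restricts to zero on $H_j$. By Lemma \ref{exponent}, $\alpha_{H_j}(w_i)=0$, which proves the claim.

Now put $H=H_l$ and $U=U_l$, let $u=\dim U$, and let $N$ be the preimage of $U$ in $M$. By the claim and Lemma \ref{lift}, there is a morphism $\sigma\colon N[-n]\to\tau_{\leq n}C$ in $D(RH)$ lifting the inclusion of $N$. In particular, every element of $N$ lifts over $H$.

Since $c_j(H)\subseteq U$, the restriction of $c_j$ to $H$ is the image of some $c_j'\in\Hh^2(H,N)=\Hom(H,\overline N)$. By \eqref{triangle}, the restriction of $\xi_j$ to $H$ differs from $\sigma_*(c_j')$ by a class coming from $\Hh^{n+2}(H,R)$. Both $\Hh^2(H,N)$ and $\Hh^{n+2}(H,R)$ are annihilated by $p$, so $pz_j$ lifts over $H$.

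Take a basis of $U$ in reduced echelon form. It provides a set $I$ of $u$ indices and elements $x_i'=x_i+\sum_{i'\notin I}a_{ii'}x_{i'}$ of $N$, for $i\in I$. As the generators have square zero,
\[
\prod_{i\in I}x_i'\;\prod_{i\notin I}(px_i)\;\prod_{j=1}^l(pz_j)=\pm\,p^{k-u+l}\,x_1\cdots x_kz_1\cdots z_l.
\]
Every factor on the left lifts over $H$. If $s$ is the largest rank of a stabilizer, then Proposition \ref{degree} gives $r-u\leq(k-u+l)+s$, as required.
\end{proof}

\section{Examples}

Throughout this section $p=2$. The bound in Theorem \ref{main} is attained by the product of the antipodal actions on $k$ spheres. The first example shows that, for $n=3$, freeness does not force the homology to be a permutation module.

\begin{example}\label{nonperm}
Let $E$ have rank $2$, and regard $S^3$ as a group. Let $Y$ be the quotient of $(S^3)^E$ by the diagonal right action of $S^3$. Then $Y$ is diffeomorphic to $(S^3)^3$, and $E$ acts on it by permuting the four coordinates of $(S^3)^E$.

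The module $\Hh_3(Y;\F_2)$ is the quotient of $\F_2E$ by its socle. Its invariants have dimension $2$ and its coinvariants have dimension $1$.

Let $E$ act on two further copies of $S^3$ by antipodal maps, through two independent characters. The product action on $X=Y\times S^3\times S^3\cong(S^3)^5$ is free. The invariants of $\Hh_3(X;\F_2)$ have dimension $4$ and its coinvariants have dimension $3$. These dimensions agree for a permutation module, so $\Hh_3(X;\F_2)$ is not one.
\end{example}

The remaining examples show that Theorem \ref{lattice} needs both of its operations.

\begin{example}\label{needH}
Let $E$ have rank $3$ and let $M=RE$, so that $k=8$. Every diagonal $RE$-sublattice of $M$ is contained in the span of the eight elements $\sum_g\chi(g)g$. The index of this span is the absolute value of the determinant of the character table, namely $8^4=2^{12}$. This exceeds $2^k$, so we cannot take $H=E$.
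\end{example}

\begin{example}\label{needN}
Let $E$ have rank $2$ and let $M=R$, so that $k=1$. Let $y_1,y_2$ be a basis of $\Hh^2(E,R)$. The class
\[
y_1^2+y_1y_2+y_2^2\in\Ext^4_{RE}(M,R)
\]
is nonzero on each subgroup of index $2$, so we cannot take $N=M$. By contrast, every class in $\Hh^2(E,R)$ vanishes on a subgroup of index at most $2$. This is why passing to subgroups is effective for products of circles, while for $n=3$ the lattice must be allowed to change as well.
\end{example}

\end{document}
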